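\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sRhat}{\widehat{\mathcal{R}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\CFL}{\mathit{CFL}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Kos}{Kos}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

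\title{Local systems and universality in knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The knot Floer complex of a knot in $S^3$ can be drawn as a collection of immersed curves decorated with local systems and a bounding chain. No knot, and no 3-manifold with torus boundary, has been known to need a nontrivial local system. We show that every local system over $\F_2$ occurs for some hyperbolic ribbon knot, and we determine exactly which closed curves of rotation number zero occur with which local systems. In particular, there are knot complements that are not of loop type, and knot Floer complexes with no basis that is both horizontally and vertically simplified. These results follow from a universality theorem for the full complex over $\F_2[U,V]$: the chain complex of any finite two-parameter diagram of finite CW complexes is a direct summand of the knot Floer complex of a knot in $S^3$.
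\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\F=\Z/2\Z$, $\sR=\F[U,V]$ and $\sRhat=\sR/(UV)$. The knot Floer complex $\CFK_\sR(K)$ of a knot $K\subset S^3$, due to Ozsv\'ath and Szab\'o \cite{OS:knots} and to Rasmussen \cite{Ras}, is a finitely generated free complex over $\sR$. It has a bigrading $(\gr_w,\gr_z)$ with $\gr_w\equiv\gr_z \pmod 2$, in which $U$, $V$ and $\partial$ have degrees $(-2,0)$, $(0,-2)$ and $(-1,-1)$. Building on joint work with Rasmussen and Watson \cite{HRW,HRW2}, Hanselman showed that any such complex can be drawn as a decorated immersed multicurve in a marked strip \cite{Han}. The quotient $\CFK_{\sRhat}(K)$ determines the curves and a local system on each closed curve, and a bounding chain records the rest.

This describes the complexes that algebra allows, but it does not say which of them come from knots. In particular, it has been open since immersed curve invariants were introduced whether a nontrivial local system ever occurs. We show that all of them do. We deduce this from a general realization theorem for the full complex over $\sR$.

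\subsection{Realizing complexes}

By a \emph{diagram} $Z$ we mean a family of finite pointed CW complexes $Z_v$, indexed by $v\in\Z^2$ and equal to a point for all but finitely many $v$, together with pointed cellular maps $Z_v\to Z_{v+(1,0)}$ and $Z_v\to Z_{v+(0,1)}$ that form commutative squares. Its reduced cellular chains
\[
C(Z)=\bigoplus_{v\in\Z^2}\widetilde C_*(Z_v;\F)
\]
form a bigraded complex of $\sR$-modules. Here $U$ and $V$ act by the two families of maps, and an $h$-cell of $Z_v$ has bigrading $(h,h)-2v$.

\begin{theorem}\label{thm:main}
For every diagram $Z$ there is a hyperbolic ribbon knot $K\subset S^3$ such that $\CFK_\sR(K)$ has a direct summand that is quasi-isomorphic to $C(Z)$ as a bigraded complex over $\sR$.
\end{theorem}

\begin{corollary}\label{cor:modules}
Every finite-dimensional bigraded $\sR$-module with $\gr_w\equiv\gr_z\pmod 2$ is a direct summand of $H_*(\CFK_\sR(K))$ for some hyperbolic ribbon knot $K$.
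\end{corollary}

Thus the classification of the summands of knot Floer complexes contains the classification of two-parameter persistence modules \cite{CZ}, which is a wild problem.

\subsection{Realizing curves and local systems}

Let $\gamma$ be a primitive graded closed curve in the marked strip, carrying a local system $P\in GL_r(\F)$, and let $\widehat C(\gamma,P)$ be the corresponding complex over $\sRhat$ (see Section \ref{sec:curves}). We say that $(\gamma,P)$ \emph{occurs} for $K$ if $\widehat C(\gamma,P)$ is a direct summand of $\CFK_{\sRhat}(K)$. For indecomposable $P$, this says that $(\gamma,P)$ is a component of the immersed curve invariant of $K$. We say that $(\gamma,P)$ is \emph{unobstructed to first order} if its differential lifts to a homogeneous matrix $\widetilde\partial$ over $\sR$ with $\widetilde\partial^{\,2}\equiv 0 \pmod{(UV)^2}$.

\begin{theorem}\label{thm:curves}
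Suppose that $\gamma$ has rotation number zero. Then $(\gamma,P)$ occurs for some knot in $S^3$ if and only if it is unobstructed to first order, and the knot can be taken to be hyperbolic and ribbon. In particular, if $\gamma$ has no arc of length one, then it occurs with every local system.
\end{theorem}

\begin{corollary}\label{cor:loop}
There are hyperbolic ribbon knots $K\subset S^3$ whose complement is not of loop type and for which $\CFK_\sR(K)$ has no basis that is both horizontally and vertically simplified.
\end{corollary}

\subsection{Relationship to earlier work}

Hanselman and Watson introduced manifolds of loop type in \cite{HW}. In the language of \cite{HRW}, these are the manifolds whose curves need no local systems. The papers \cite{HRW,HRW2} note that no other manifold is known, and expect that some exist. For knots in arbitrary 3-manifolds the problem is recorded as open in \cite[Section 12.3]{Han}, alongside an algebraic example; see \cite{Han2} for a recent survey of the subject. Classifications of complexes over $\sRhat$ also appear in \cite{KWZ,Pop1}. Earlier results on the problem excluded local systems for special knots: Petkova's work covers thin knots \cite{Pet}, and Popovi\'c's covers knots of width two \cite{Pop2}. Corollary \ref{cor:loop} answers \cite[Question 1.2]{Pop2}. Theorem \ref{thm:main} is a chain-level contribution to the geography problem of Hedden and Watson \cite{HeW}.

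Several of our tools are adapted from earlier work. The saddle maps in Section \ref{sec:bands} are Sarkar's \cite{Sar}. The conclusion we draw from them resembles Zemke's theorem that the complex of a band connected sum contains that of the connected sum \cite{Zem3}, although our links are not split. Section \ref{sec:cables} combines the winding argument of the large surgery theorem \cite{OS:knots} with a version of Hedden's diagrams for cables \cite{Hed}. Finding simplicial chains in a graded piece of a Koszul complex goes back to Hochster \cite{Hoc}, and the first order condition is the weak lifting condition of Auslander, Ding and Solberg \cite{ADS}.

\subsection{An example}\label{sec:example}

Take four copies $F_1,\dots,F_4$ of $\sRhat^r$, with arrows
\[
F_1\xrightarrow{\ U^a\ }F_2\xrightarrow{\ V^b\ }F_4,\qquad F_1\xrightarrow{\ V^b\ }F_3\xrightarrow{\ U^aP\ }F_4 .
\]
This $a\times b$ box is the complex of a curve of rotation number zero with local system $P$. The obvious lift of its differential has square $U^aV^b(1+P)$. So if $a,b\ge2$, the box occurs with every $P$. Changing the lift changes the entries of its square by elements of $UV\cdot(U^a,V^b,UV)$. So if $\min(a,b)=1$, the box occurs only with $P=1$.

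When $P\neq1$, the summand of $\CFK_\sR(K)$ that we produce consists of two copies of the box joined by diagonal arrows.

\subsection{Organization}

The proof uses two operations on links that imitate operations of commutative algebra, modulo high powers of the variables. Section \ref{sec:links} sets up this notion of approximation and shows how to pass from approximate summands to exact ones. In Section \ref{sec:bands} we use a band sum to identify the variables of two components. In Section \ref{sec:cables} we use cabling to extract a single Alexander grading. Section \ref{sec:construction} applies these operations to Hopf links and torus knots and proves Theorem \ref{thm:main}. We deduce the results on curves in Section \ref{sec:curves}, and we discuss what remains open in Section \ref{sec:further}.

\section{Link Floer complexes and their truncations}\label{sec:links}

\subsection{Algebraic conventions}

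Let $\sR_n=\F[U_1,V_1,\dots,U_n,V_n]$ and $W_i=U_iV_i$. We grade $\sR_n$ by $(\gr_w,A_1,\dots,A_n)$, where $U_i$ lowers $\gr_w$ by two and $A_i$ by one, and $V_i$ raises $A_i$ by one. This grading determines the polynomial degree. For $\sR_1=\sR$ we have $\gr_z=\gr_w-2A_1$. A \emph{free complex} is a finitely generated free graded module with a differential of degree $(-1,0,\dots,0)$. For a homogeneous element $f$, let $\Cone(f)$ have basis $1,\xi$ with $\partial\xi=f$, and let $\Kos(f_1,\dots,f_r)=\bigotimes_i\Cone(f_i)$.

We use two standard facts. First, since $\sR_n$ has finite global dimension, the morphisms out of a free complex in the derived category are just homotopy classes of chain maps. Second, every free complex is homotopy equivalent to a reduced one (no matrix entry of $\partial$ is a unit), which is unique up to isomorphism. The degree zero chain endomorphisms of a reduced complex form a finite-dimensional algebra, so Fitting's lemma and the Krull--Schmidt theorem apply.

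Write $X\prec Y$ if $X$ is a homotopy retract of a finite direct sum of shifted copies of $Y$. This relation is transitive and respects tensor products and base change. It can be checked with inhomogeneous maps: if $gf\simeq1$, then the homogeneous components satisfy $\sum_d g_{-d}f_d\simeq1$. If $X$ is reduced and indecomposable and $X\prec Y$, then a shift of $X$ is a direct summand of $Y$.

\subsection{Link Floer complexes}

For an oriented, ordered $n$-component link $L\subset S^3$, let $\CFL(L)$ be its link Floer complex over $\sR_n$ \cite{OS:links}. It is computed from a Heegaard diagram with basepoints $w_i,z_i$ on the $i$th component, and a domain $\phi$ is counted with the \emph{weight} $\prod_iU_i^{n_{w_i}(\phi)}V_i^{n_{z_i}(\phi)}$. For a knot, $\CFL(K)=\CFK_\sR(K)$. Absolute gradings play no role until Section \ref{sec:proof}. We need the following known facts.

\begin{itemize}
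\item[(F1)] The complex of a connected sum is the tensor product over the two variables of the joined component \cite{OS:links,Zem2}. Reversing the $i$th component exchanges $U_i$ and $V_i$. The reversed mirror $-K$ of a knot has the dual complex.
\item[(F2)] The two-component unlink has complex $\Cone(W_1+W_2)$. The negative Hopf link has generators $x,y,r,r'$ with $\partial r=U_2x+U_1y$ and $\partial r'=V_1x+V_2y$. Both are read off from genus zero diagrams.
\item[(F3)] The torus knot $T_{p,p+1}$ has generators $x_0,\dots,x_{p-1},y_1,\dots,y_{p-1}$ with $\partial y_i=U^ix_{i-1}+V^{p-i}x_i$ \cite{OS:lens}.
\item[(F4)] Suppose that one component of $L$ carries four basepoints. Weight its two $w$ basepoints by $U$ and $U'$, and both of its $z$ basepoints by $V$. The resulting complex is homotopy equivalent to $\CFL(L)[U']\otimes\Cone(U+U')$. This is the quasi-stabilization formula \cite{MO,Zem1}.
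\end{itemize}

\subsection{Approximable complexes}

Let $B_{a,b}=\Kos(U^a,V^b)$, the free resolution of $\sR/(U^a,V^b)$.

\begin{lemma}\label{lem:box}
Let $a,b\ge1$ and $T=T_{a+b,a+b+1}$. Then a shift of $B_{a,b}$ is a direct summand of $\CFL(T\#T)$.
\end{lemma}

\begin{proof}
In the tensor square of the complex in (F3), the elements
\[
y_a\otimes y_a,\quad x_{a-1}\otimes y_a+y_a\otimes x_{a-1},\quad x_a\otimes y_a+y_a\otimes x_a,\quad x_{a-1}\otimes x_a+x_a\otimes x_{a-1}
\]
span a copy of $B_{a,b}$. Every arrow into $x_{a-1}$ or $x_a$ has its coefficient in $(U^a,V^b)$. So taking the coefficient of $x_a\otimes x_{a-1}$ defines a chain map to $\sR/(U^a,V^b)$. Its restriction to $B_{a,b}$ is a quasi-isomorphism.
\end{proof}

Let $I_k=(U_1^k,V_1^k,\dots,U_n^k,V_n^k)\subset\sR_n$, and let $B_k$ be the Koszul complex on these $2n$ elements. We abbreviate $X/I_kX$ to $X/I_k$.

\begin{definition}
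A free complex $X$ over $\sR_n$ is \emph{approximable} if for every $k$ there is an $n$-component link $L\subset S^3$ with $X/I_k\prec\CFL(L)/I_k$.
\end{definition}

\begin{lemma}\label{lem:exact}
For every link $L$ and every $k$ there is a link $L'$ with the following property: if $X$ is free and $X/I_k\prec\CFL(L)/I_k$, then $X\otimes B_k\prec\CFL(L')$.
\end{lemma}

\begin{proof}
For a free complex $Y$, the map $Y\otimes B_k\to Y/I_k$ is a quasi-isomorphism. Passing through the derived category, we get $X\otimes B_k\prec\CFL(L)\otimes B_k$. Now add the knot from Lemma \ref{lem:box}, with $a=b=k$, to every component of $L$ by connected sum.
\end{proof}

We record three elementary properties.
\begin{itemize}
\item[(A1)] If for every $k$ there is an approximable $Y$ with $X/I_k\prec Y/I_k$, then $X$ is approximable.
\item[(A2)] By (F1), approximability is preserved by tensor products over the variables of one component, by exchanging $U_i$ and $V_i$, and by reordering the components.
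\item[(A3)] $\Cone(U^a)$ is approximable for $a\ge1$. Indeed, if $p\ge a+k$ in (F3), then $y_a$ and $x_{a-1}$ span a direct summand modulo $I_k$.
\end{itemize}

\section{Band sums}\label{sec:bands}

In this section $n\ge2$, and we merge the first two components. Put $\sR'=\sR_n/(V_1+V_2)$, write $V$ for the class of $V_1$, and let $\delta=U_1+U_2$. We grade $\sR'$ using $A_1+A_2$ in place of $A_1$ and $A_2$. Then $\sR'=\sR_{n-1}[U_2]$, where the merged component has the variables $U_1$ and $V$. For a complex $X$ over $\sR_n$, write $X'=X\otimes\sR'$ and $\overline X=X'/\delta X'$. Thus $\overline X$ is obtained by identifying the variables of the two components.

\begin{lemma}\label{lem:saddle}
For every $n$-component link $L$ there is an $(n-1)$-component link $L'$ such that multiplication by $V$ on $\CFL(L)'$ factors, up to homotopy, through $\CFL(L')[U_2]\otimes\Cone(\delta)$.
\end{lemma}

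\begin{proof}
We first find a diagram for $L$ in which $z_1$ and $z_2$ lie in opposite quadrants at a point $c\in\ba\cap\bb$. Join $z_1$ to $z_2$ by an arc $\lambda$ in the complement of $L$. Give the exterior of $L\cup\lambda$ a meridional suture at each of the other basepoints, and one more suture, the oriented band sum along $\lambda$ of the meridians at $z_1$ and $z_2$. Take a Heegaard diagram of this balanced sutured manifold \cite{Juh} and cap off its boundary with disks, the last of which contains $z_1$ and $z_2$. Add an $\alpha$ circle and a $\beta$ circle, each bounding a disk in its handlebody that separates the strands of the first two components. Each new circle can be taken to cross the last disk in a single arc, and we arrange these arcs in an X. We make the diagram admissible by isotopies away from this disk.

Now move $z_1$ and $z_2$ to the other two quadrants at $c$. The new diagram represents a link $L'\subset S^3$ in which the first two components have been merged into one component with four basepoints. By (F4), its complex over $\sR'$ is $\CFL(L')[U_2]\otimes\Cone(\delta)$.

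Let $e(\x)=1$ if $c\in\x$, and $e(\x)=0$ otherwise. For a domain from $\x$ to $\y$, the total multiplicities at the old and the new pair of basepoints differ by $e(\x)-e(\y)$, up to a fixed sign. Hence $\x\mapsto V^{e(\x)}\x$ and $\x\mapsto V^{1-e(\x)}\x$ are chain maps between the two complexes, in opposite directions. Their composite is $V$.
\end{proof}

The next argument removes the factor of $V$, by comparing two null-homotopies of $V\delta=W_1+W_2$.

\begin{proposition}\label{prop:band}
Let $X$ be a free complex over $\sR_n$ such that $X\otimes\Cone(W_1+W_2)$ is approximable. For every $k$ there is an $(n-1)$-component link $L'$ with the following property. Each direct summand $Y$ of $X$ admits a degree zero chain map $g\colon Y'\to Y'$ such that
\begin{enumerate}
\item $V\delta(1+g)$ is null-homotopic, and
\item if $g$ is invertible, then $\overline Y/I_k\prec\CFL(L')/I_k$.
\end{enumerate}
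\end{proposition}

\begin{proof}
Increasing $k$ strengthens the conclusion, so we may take $k$ large compared with the differences in grading between generators of $X$. Choose $L$ with $(X\otimes\Cone(W_1+W_2))/I_k\prec\CFL(L)/I_k$, and take $L'$ from Lemma \ref{lem:saddle}.

We first work over $\sR'/I_k$. Let $Q=Y'\otimes\Cone(V\delta)=Y'\oplus\xi Y'$, where $\partial\xi=V\delta$. By Lemma \ref{lem:saddle} there are a finite sum $G$ of copies of $\CFL(L')[U_2]$, chain maps
\[
Q\xrightarrow{\ \phi\ }G\otimes\Cone(\delta)\xrightarrow{\ \psi\ }Q,
\]
and a homotopy $\eta$ with $\psi\phi=V+[\partial,\eta]$. Let $\theta$ be the standard null-homotopy of $\delta$ on $G\otimes\Cone(\delta)$, which takes one copy of $G$ identically to the other. Then $h=\psi\theta\phi+\delta\eta$ satisfies $[\partial,h]=V\delta$.

For $y\in Y'$ write $h(y)=h_0(y)+\xi g(y)$. The two components of the equation $[\partial,h](y)=V\delta y$ are
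\begin{equation}\label{eq:g}
[\partial,g]=0,\qquad [\partial,h_0]=V\delta(1+g).
\end{equation}
Modulo $\delta$, the map $\theta$ is a chain map that factors through $G$. The inclusion $Y'\to Q$ and the projection $Q\to\xi Y'$ are chain maps. So, modulo $\delta$, the map $g$ factors through a sum of copies of $\CFL(L')/I_k$.

All of this persists when we replace $g$ by its component of degree zero and $h_0$ by the matching component. The entries of $g$, of $h_0$, and of both sides of \eqref{eq:g} then have polynomial degree bounded in terms of $X$ alone. Since $k$ is large, they lift uniquely to $\sR'$, and \eqref{eq:g} holds there. Both claims follow.
\end{proof}

\begin{corollary}\label{cor:merge}
Suppose that $X\otimes\Cone(W_1+W_2)$ is approximable, and that $V\delta$ does not lie in the ideal of $\sR'$ generated by the matrix entries of the differential of $X'$. Then $\overline X$ is approximable.
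\end{corollary}

\begin{proof}
The entries of a null-homotopic map lie in that ideal. So no entry of $1+g$ is a unit, and $g$ is invertible by Nakayama's lemma.
\end{proof}

\begin{corollary}\label{cor:last}
Let $C$ be a reduced free complex over $\sR=\F[U_1,V_1]$ such that $C[U_2,V_2]\otimes\Cone(W_1+W_2)$ is approximable. For every $k$ there is a knot $K$ such that $Y/I_k\prec\CFL(K)/I_k$ for every indecomposable summand $Y$ of $C$ on which $V$ is not null-homotopic.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:band} to $X=C[U_2,V_2]$. On $Y[U_2]$ write $1+g=\sum_je_jU_2^j$, where the $e_j$ are chain endomorphisms of $Y$. The coefficient of $U_2$ in $V(U_1+U_2)(1+g)\simeq0$ gives $V(e_0+U_1e_1)\simeq0$. So $e_0+U_1e_1$ is not invertible, and it is nilpotent by Fitting's lemma. It agrees with $1+g$ when all the variables are set to zero. Hence $g$ is invertible.
\end{proof}

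\section{Cabling}\label{sec:cables}

For a graded complex $X$ over $\sR_n$, let $X_s$ be its part in grading $A_n=s$. This is a complex over $\sR_{n-1}[W_n]$, and we define
\[
E_sX=X_s\otimes_{\F[W_n]}\F[U_n,V_n].
\]
If $X$ is free with homogeneous basis $\{x\}$, then $E_sX$ is free with basis $\{m_xx\}$. Here $m_x$ is $U_n^{A_n(x)-s}$ or $V_n^{s-A_n(x)}$, whichever has a nonnegative exponent.

\begin{proposition}\label{prop:extract}
If $X$ is approximable, then so is $E_sX$.
\end{proposition}

For the complex of a link, $E_s$ corresponds to large surgery on the last component. We will show that the complex of such a surgery appears, to any prescribed order, in the complex of a cable. Both steps rest on the same count of triangles.

\subsection{Small triangles}

Fix a link $L$ with last component $J$. Choose a weakly admissible diagram $(\Sigma,\ba,\bb\cup\{\mu\})$ for $L$ in which $\mu$ is a meridian of $J$, with $w_n$ and $z_n$ next to each other on its two sides. Linking number with $J$ gives a homomorphism $\ell\colon H_1(\Sigma)\to\Z$ that vanishes on $\ba$ and $\bb$ and has $\ell(\mu)=1$. We allow $w_n$ and $z_n$ to be moved within their component of $\Sigma\setminus(\ba\cup\bb)$.

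Let $c,d\subset\Sigma\setminus\bb$ be simple closed curves that meet transversally in a single point $\theta$. Suppose that $c$ has a thin annular neighborhood $\sA$, crossed by $\ba$ in spanning arcs, in which $d$ is a spiral. Let $\bb'$ be small Hamiltonian translates of $\bb$, and call the bigons between $\bb$ and $\bb'$ \emph{thin}. Write $\sC(c)$ and $\sC(d)$ for the Floer complexes over $\sR_n$ of $(\ba,\bb\cup\{c\})$ and $(\ba,\bb'\cup\{d\})$. Counting holomorphic triangles with a corner at the top generator $\Theta$ of $(\bb'\cup\{d\},\bb\cup\{c\})$ gives a chain map $F\colon\sC(d)\to\sC(c)$ with power series coefficients. Admissibility is checked below.

A generator $\x$ of $\sC(c)$ has its point of $c$ on one of the spanning arcs. Moving that point to the successive intersections of the arc with $d$, and moving the other points to the nearby points of $\bb'$, gives generators $\x_j$ of $\sC(d)$. These are all the generators whose point of $d$ lies in $\sA$. For one handedness of the spiral, which we always choose, there is a \emph{small triangle} in $\pi_2(\x_j,\Theta,\x)$. It is supported in $\sA$ and the thin bigons, it has index zero, and its holomorphic count is odd \cite[Section 4]{OS:knots}.

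\begin{lemma}\label{lem:triangles}
Suppose that no triply periodic domain that vanishes at all the basepoints has $c$ or $d$ in its boundary. For each generator $\x$ of $\sC(c)$, choose one of the $\x_j$ and call it $\x'$. Let $\psi_\x$ be its small triangle and $m_\x$ the weight of $\psi_\x$. Then the matrix over $\F$ whose $(\x,\y)$ entry is the coefficient of $m_\y\y$ in $F(\x')$ is invertible.
\end{lemma}

\begin{proof}
A triply periodic domain that vanishes at the basepoints is the sum of a periodic domain supported in the thin bigons and one with boundary in $\ba\cup\bb$. The latter, if nonzero, has both signs by admissibility. So we can give the components of $\Sigma\setminus(\ba\cup\bb)$ positive areas for which all domains of the latter kind have area zero. Spread the area of each component over its part outside $\sA$ and the thin bigons. Then every triply periodic domain that vanishes at the basepoints has area zero. In particular, the triple diagram is weakly admissible.

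Write $\x\to\y$ if there is a nonnegative class in $\pi_2(\x',\Theta,\y)$ of weight $m_\y$, other than $\psi_\x$. It suffices to show that these arrows form no directed cycle, of any positive length, since the matrix is then unitriangular.

Suppose that classes $\psi_i\colon\x^i\to\x^{i+1}$ form a cycle. Then $\sum_i(\psi_i-\psi_{\x^i})$ is triply periodic and vanishes at the basepoints, so it has area zero. Small triangles have area zero, so every $\psi_i$ is supported in $\sA$ and the thin bigons. The curves $\ba$ meet this set in short arcs, each containing one point of $\bb\cup\{c\}$. It follows that $\x^{i+1}=\x^i$. Hence $\psi_i-\psi_{\x^i}$ is a periodic domain that vanishes at the basepoints and is supported in the thin bigons. If it were nonzero, it would be negative on an entire thin bigon. But $\psi_{\x^i}$ vanishes on part of each thin bigon, and $\psi_i\ge0$. So $\psi_i=\psi_{\x^i}$, a contradiction.
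\end{proof}

For generators $\y,\y'$ of $\sC(d)$, let $\epsilon(\y,\y')$ be a 1-cycle that runs from $\y$ to $\y'$ along $\ba$ and returns along $\bb'\cup\{d\}$. It is well defined up to adding attaching curves, and the boundary of any domain from $\y$ to $\y'$ is such a cycle.

\subsection{Large surgery}

Choose a curve in $\Sigma\setminus\bb$ that meets $\mu$ once and on which $\ell$ vanishes. Let $\gamma$ be obtained from it by $N$ Dehn twists along $\mu$, and orient it so that $\ell(\gamma)=N$. We let $\mu$ pass through the middle of the resulting spiral, and we place $w_n$ and $z_n$ next to $\gamma\cap\mu$, on the same side of $\gamma$. The following is the large surgery theorem of \cite{OS:knots,Ras} in the presence of other link components.

\begin{lemma}\label{lem:large}
Given $s$, for all sufficiently large $N$ and all $k$, the complex $(E_s\CFL(L))/I_k$ is isomorphic to a direct summand of $\sC(\gamma)/I_k$.
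\end{lemma}

\begin{proof}
Take $c=\mu$ and $d=\gamma$. Suppose that a triply periodic domain vanishes at the basepoints and has $i\mu+j\gamma$ in its boundary. Comparing its multiplicities at $w_n$ and $z_n$ gives $i=0$, and applying $\ell$ gives $j=0$. So Lemma \ref{lem:triangles} applies.

Index the $\x_j$ so that the small triangle has weight $U_n^j$ for $j\ge0$ and $V_n^{-j}$ for $j\le0$. Choose $\x'=\x_{A_n(\x)-s}$, so that the $m_\x\x$ form the standard basis of $\CFL(L)_s$. Combining two small triangles with a domain from $\x$ to $\y$ shows that
\[
\ell(\epsilon(\x',\y_j))\equiv\pm\big(A_n(\y)-j-s\big)\pmod N .
\]
Here $|j|\le N/2+O(1)$. If instead a generator $\y$ has its point of $\gamma$ outside $\sA$, then $\ell(\epsilon(\x',\y))\equiv N/2+O(1)$. The error terms are independent of $N$. So for large $N$ no domain connects a chosen generator to any other, and the chosen generators span a direct summand.

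The points $w_n$ and $z_n$ lie in the same region of the diagram for $\sC(\gamma)$. So this summand is $D\otimes_{\F[W_n]}\F[U_n,V_n]$ for a complex $D$ over $\sR_{n-1}[W_n]$. The map $F$, followed by projection to the grading $A_n=s$, is a chain map from $D$ to the completion of $\CFL(L)_s$. By Lemma \ref{lem:triangles} it is invertible modulo the maximal ideal. It is therefore an isomorphism modulo the $k$th powers of the variables.
\end{proof}

\subsection{Surgery inside a cable}

\begin{lemma}\label{lem:cable}
Fix $N\ge1$. For every $k$ there is an $n$-component link $L'\subset S^3$ such that $\sC(\gamma)/I_k$ is isomorphic, ignoring gradings, to a direct summand of $\CFL(L')/I_k$.
\end{lemma}

\begin{proof}
This time take $c=\gamma$, with a thin annular neighborhood $\sA$. Let $\sA'$ be a parallel annulus, disjoint from $\sA$, on the side of $\gamma$ that contains $w_n$ and $z_n$. Move these basepoints, within their region of the diagram for $\sC(\gamma)$, to the two ends of a spanning arc $a$ of $\sA'$.

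Let $p$ be large. Obtain $d$ from $\mu$ by $p$ Dehn twists in $\sA$ and $p$ opposite twists in $\sA'$, with $\gamma$ passing through the middle of the first spiral. Then $d$ is isotopic to $\mu$ in $\Sigma\setminus\bb$, so $\sC(d)=\CFL(L')$ for a link $L'\subset S^3$. (It is obtained by replacing $J$ with a cable of winding number $p$.) Orient $d$ and $a$ so that $\ell(d)=1$ and $a\cdot d=p$.

Suppose that a triply periodic domain vanishes at the basepoints and has $i\gamma+jd$ in its boundary. Intersecting the boundary with $a$ gives $j=0$, and applying $\ell$ gives $i=0$. So Lemma \ref{lem:triangles} applies, and now every small triangle has weight $1$.

We next compute the Alexander grading $A_n$ on $\sC(d)$. The function $\epsilon\mapsto p\,\ell(\epsilon)-a\cdot\epsilon$ vanishes on every attaching curve. On the boundary of a domain it equals $\pm(n_{z_n}-n_{w_n})$. So its value on $\epsilon(\y,\y')$ is $A_n(\y)-A_n(\y')$, up to a fixed sign.

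Cut $d$ in the middle of its spiral in $\sA'$. For a generator $\y$, consider the path in the cut curve from $\theta$ to the point of $\y$ on $d$. Let $u(\y)$ be its number of turns in $\sA$, and let $v(\y)$ be its number of crossings with $a$, both counted positively in the direction of $d$. Then $|v(\y)|\le p/2+1$. Moreover $v(\x_j)=0$, while $|u(\y)|\ge p/2-1$ if $\y$ is not of the form $\x_j$. Use these paths to form the cycles $\epsilon$, measuring from a fixed generator whose point of $d$ is within one turn of $\theta$. Up to an overall sign and an additive constant, we obtain
\[
A_n(\y)=p\,q(\y)-v(\y),\qquad q(\y)=\pm N\big(u(\y)-v(\y)\big)+O(1).
\]
Here the integer $q(\y)$ is the value of $\ell$ on the cycle, and the error term is independent of $p$. The second formula holds because a turn in $\sA$ and a turn in $\sA'$ are homologous to $\gamma$ with opposite signs. For the same reason, $j\mapsto q(\x_j)$ is an arithmetic progression with difference $\pm N$.

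For each $\x$, let $\x'$ be the unique $\x_j$ with $0\le q(\x_j)<N$; it exists when $p$ is large. We claim that a generator $\y$ with $|A_n(\y)-A_n(\x')|<k$ for some $\x$ is itself one of the chosen generators. Indeed, for $p>2k+2$ the inequality forces $q(\y)=q(\x')$ and $|v(\y)|<k$. Then $|u(\y)|$ is bounded independently of $p$. For large $p$ it follows that $\y$ has its point of $d$ in $\sA$, and $0\le q(\y)<N$, as claimed.

Every arrow between a chosen generator and any other therefore has its coefficient in $(U_n^k,V_n^k)$. So the chosen generators span a direct summand of $\sC(d)/I_k$. By Lemma \ref{lem:triangles}, $F$ maps this summand isomorphically onto $\sC(\gamma)/I_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extract}]
By Lemmas \ref{lem:large} and \ref{lem:cable}, any finite sum of complexes $E_t\CFL(L)$, for a fixed link $L$, is approximable. This is because one value of $N$ serves for finitely many $t$. By Lemma \ref{lem:exact} and (A1), it follows that $E_s(X\otimes B_j)$ is approximable for every $j$.

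Given $k$, take $j\ge k+|A_n(x)-s|$ for all basis elements $x$ of $X$. Then $E_s(I_jX)\subset I_kE_sX$, so there are chain maps
\[
E_sX\longrightarrow E_s(X\otimes B_j)\longrightarrow E_s(X/I_j)\longrightarrow(E_sX)/I_k
\]
whose composite is the quotient map. Reducing modulo $I_k$ gives $(E_sX)/I_k\prec E_s(X\otimes B_j)/I_k$, and we conclude by (A1).
\end{proof}

\section{Knots from diagrams of spaces}\label{sec:construction}

Let $\sU_n=\Kos(W_1+W_2,\dots,W_1+W_n)$ be the complex of the $n$-component unlink. Up to isomorphism it is symmetric in the components. Its differential involves only the $W_i$, so $E_s(X\otimes\sU_n)\cong(E_sX)\otimes\sU_n$.

\subsection{Koszul complexes}

\begin{lemma}\label{lem:koszul}
If $m_1,\dots,m_r\in\sR_n$ are monomials of degree at least three, then $\Kos(m_1,\dots,m_r)\otimes\sU_n$ is approximable.
\end{lemma}

\begin{proof}
We start with the single monomial $U_1\cdots U_e$ and $n=e+1$. Let $H_i$ be the Hopf link complex of (F2) on the components $i$ and $n$:
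\[
\partial r_i=U_nx_i+U_iy_i,\qquad\partial r_i'=V_ix_i+V_ny_i.
\]
Normalize $A_n$ to be $0$ on $y_i,r_i$ and $1$ on $x_i,r_i'$. The tensor product $M=H_1\otimes\dots\otimes H_e$ over $\F[U_n,V_n]$ is the complex of a link, and its generators satisfy $0\le A_n\le e$.

It follows that $M_e$ is obtained from $M$ by setting $(U_n,V_n)=(W_n,1)$, and $M_0$ by setting $(U_n,V_n)=(1,W_n)$. In either case, cancelling the unit arrow in $H_i$ leaves $\Cone(W_n+W_i)$. So $M_e$ and $M_0$ are both resolutions of $\sR_e[W_n]/(W_n+W_1,\dots,W_n+W_e)$, with generators $\bigotimes x_i$ and $\bigotimes y_i$ respectively. Since $U_nx_i$ is homologous to $U_iy_i$, the map $U_n^e\colon M_e\to M_0$ induces multiplication by $U_1\cdots U_e$. Therefore
\[
E_0\big(M\otimes\Cone(U_n^e)\big)\simeq\Cone(U_1\cdots U_e)\otimes\sU_{e+1}.
\]
This complex is approximable by (A2), (A3) and Proposition \ref{prop:extract}.

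In general, take one such complex for each $m_i$, with $e=\deg m_i$. Exchange $U$ and $V$ on the components that are to supply the $V$ factors of $m_i$. Tensor these complexes together along their last components, and tensor with unlink complexes to add unused components as needed. By (A2), this proves the lemma for monomials of the required degrees in which every factor has a component of its own.

It remains to identify components two at a time. To merge the first two of $n'$ components, apply Corollary \ref{cor:merge} to the tensor product of the Koszul complex with $\bigotimes_{i=3}^{n'}\Cone(W_1+W_i)$. The monomials have degree at least three, so the quadratic part of the relevant ideal is spanned by the elements $U_1V+W_i$ with $i\ge3$. It does not contain $V\delta$.
\end{proof}

\subsection{Weighted simplicial complexes}

Let $\Delta$ be a simplicial complex whose vertices lie in $\{1,\dots,r\}$, and let $\omega_1,\dots,\omega_r\in\sR$ be monomials, possibly equal to $1$. Let $C(\Delta,\omega)$ be the subcomplex of $\Kos(\omega_1,\dots,\omega_r)$ spanned by the faces of $\Delta$, including the empty face. Thus
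\[
\partial e_S=\sum_{i\in S}\omega_i\,e_{S\setminus i}.
\]

\begin{proposition}\label{prop:simplicial}
The complex $C(\Delta,\omega)[U_2,V_2]\otimes\sU_2$ is approximable.
\end{proposition}

\begin{proof}
After increasing $r$ we may assume that $\{1,\dots,r\}$ is not a face. List the subsets that are not faces as $T_2,\dots,T_n$, and regard $\sR$ as $\F[U_1,V_1]\subset\sR_n$. For $k\ge3$, put
\[
m_i=\omega_i\prod_{t\,:\,i\in T_t}U_t^k .
\]
By Lemma \ref{lem:koszul}, $\Kos(m_1,\dots,m_r)\otimes\sU_n$ is approximable. Its Koszul generators have $A_t(e_S)=-k|S\cap T_t|$ for $t\ge2$.

For each $t\ge2$ in turn, apply Proposition \ref{prop:extract} to the $t$th component, in the grading $A_t=-k(|T_t|-1)$. This multiplies $e_S$ by $V_t^k$ if $T_t\subset S$, and by $U_t^{k(|T_t|-1-|S\cap T_t|)}$ otherwise. The result is an approximable complex $X\otimes\sU_n$, where $X$ has basis $e'_S$ and
\[
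\partial e'_S=\sum_{i\in S}\omega_i\Big(\prod_{t\,:\,i\in T_t\subset S}W_t^k\Big)e'_{S\setminus i}.
\]
The faces span a copy of $C(\Delta,\omega)\otimes_\sR\sR_n$. If $S$ is not a face, then $S=T_t$ for some $t$, and every arrow out of $e'_S$ vanishes modulo $I_k$. So the faces span a direct summand modulo $I_k$. By (A1), $C(\Delta,\omega)\otimes_\sR\sU_n$ is approximable.

Replace $C(\Delta,\omega)$ by its reduced model. As long as $n>2$, we merge the last two components by applying Corollary \ref{cor:merge} to $C(\Delta,\omega)\otimes_\sR\sU_{n-1}[U_n,V_n]$. The entries of its differential lie in $(V_1,U_1,\dots,U_{n-1})$, and this ideal does not contain $V_{n-1}(U_{n-1}+U_n)$.
\end{proof}

\begin{lemma}\label{lem:model}
For every diagram $Z$, a shift of $C(Z)$ is quasi-isomorphic to some $C(\Delta,\omega)$, where $\Delta$ has a vertex of weight $1$.
\end{lemma}

\begin{proof}
After a translation, $Z_v$ is a point unless $v\in[0,N-1]^2$, for some $N\ge1$. We first build a finite simplicial complex $\Gamma$ with a monotone function $f=(f_1,f_2)$ from its faces to the lattice points of $[0,N]^2$, where $f(\emptyset)=0$. The subcomplexes $\Gamma_v=\{f\le v\}$ will come with homotopy equivalences $\Gamma_v\to Z_v$ that commute with the structure maps.

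Go through the lattice points in an order refining the product order. At $v$, the union of the $\Gamma_u$ with $u<v$ maps to $Z_v$. Using simplicial approximation and a simplicial mapping cylinder, we embed this union as a full subcomplex of a finite complex $\Gamma_v$, over which the map extends to a homotopy equivalence. Give the new faces the value $f=v$.

Let $C(\Gamma,f)$ be the free $\sR$-module on the faces of $\Gamma$, with
\[
\partial\sigma=\sum_\tau U^{f_1(\sigma)-f_1(\tau)}V^{f_2(\sigma)-f_2(\tau)}\tau,
\]
where $\tau$ runs over the facets of $\sigma$. This is the direct sum over $v\ge0$ of the augmented chain complexes of the $\Gamma_v$. By the natural comparisons between simplicial, singular and cellular chains, it is quasi-isomorphic to $C(Z)$.

We now replace $f$ by vertex weights. Let $G_0$ be the graph with vertices $x,y,y'$ and the single edge $xy'$, and let $G_1\subset G_0$ consist of the vertices $x$ and $y$. Give $x$ weight $U$, and give $y$ and $y'$ weight $1$. Define $\epsilon_i\colon C(G_i)\to\sR$ by
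\[
\epsilon_1(x)=1,\qquad\epsilon_0(x)=U,\qquad\epsilon_0(y')=1,
\]
and by zero on all other faces. The homologies of $C(G_1)$ and $C(G_0)$ are freely generated by $x+Uy$ and $y+y'$. So both maps are homotopy equivalences, and $\epsilon_0$ restricts to $U\epsilon_1$.

Take a copy of $G_0$ for each pair $(t,i)\in\{1,2\}\times\{1,\dots,N\}$, using $V$ in place of $U$ when $t=2$. Give the vertices of $\Gamma$ weight $1$. In the join of $\Gamma$ with all these copies, let $\Delta$ consist of the faces $\sigma\cup\bigcup\rho_{t,i}$ such that $\rho_{t,i}\in G_1$ whenever $i\le f_t(\sigma)$. This is a subcomplex because $f$ is monotone.

Send such a face to $\big(\prod_{t,i}\epsilon(\rho_{t,i})\big)\sigma$, where $\epsilon$ means $\epsilon_1$ if $i\le f_t(\sigma)$ and $\epsilon_0$ otherwise. The relation between $\epsilon_0$ and $\epsilon_1$ makes this a homogeneous chain map $C(\Delta,\omega)\to C(\Gamma,f)$. Filtering by the dimension of $\sigma$ shows that it is a quasi-isomorphism.
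\end{proof}

\subsection{The realization theorem}\label{sec:proof}

We use Zemke's theorem that a ribbon concordance from $K_0$ to $K_1$ makes $\CFK_\sR(K_0)$ a bigraded direct summand of $\CFK_\sR(K_1)$, up to homotopy \cite[Theorem 1.7]{Zem3}. In particular, the complex of a ribbon knot has $\sR$ as a summand.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sT$ be the class of reduced complexes with finite-dimensional homology that are direct summands, with their absolute bigradings, of the complex of a ribbon knot. By (F1), $\sT$ is closed under tensor products. It is also closed under direct sums: by the Krull--Schmidt theorem, a ribbon knot with a summand $Y\in\sT$ has the summand $\sR\oplus Y$, and we take a connected sum. Applying the construction $K\#{-K}$ to the knot of Lemma \ref{lem:box} shows that $B_{a,b}\otimes B_{a,b}^*\in\sT$.

Let $C$ be the reduced free model of $C(Z)$, and let $Y$ be an indecomposable summand of $C$. We will show that $Y\in\sT$. Since $H_*(Y)$ is finite-dimensional, so is the homology of the endomorphism complex of $Y$. So $U^k$ and $V^k$ are null-homotopic on $Y$ for some $k$. For $a,b\ge k$, tensoring $Y$ with $B_{a,b}$ or with its dual therefore gives a direct sum of four shifted copies of $Y$.

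Suppose first that $V$ is not null-homotopic on $Y$. Take the weighted complex of Lemma \ref{lem:model} and add an isolated vertex of weight $1$. Up to shifts, this changes $C$ to $C\oplus\sR$. By Proposition \ref{prop:simplicial}, Corollary \ref{cor:last} and Lemma \ref{lem:exact}, there is a single knot $K$ with
\[
Y\prec Y\otimes B_{k,k}\prec\CFL(K)\qquad\text{and}\qquad B_{k,k}\prec\CFL(K).
\]
Then $Y\prec Y\otimes B_{k,k}^*\prec\CFL(K\#{-K})$.

Suppose instead that $V$ is null-homotopic on $Y$. Then $Y$ is a summand of $Y\otimes\Cone(V)$, which is quasi-isomorphic to $Y/VY$. The latter is a free complex over $\F[U]$ with torsion homology, so it is quasi-isomorphic to a sum of modules $\sR/(U^a,V)$. Hence $Y$ is a shift of some $B_{a,1}$, and $Y\prec B_{a,1}\otimes B_{a,1}^*$.

In both cases, some shift of $Y$ lies in $\sT$. Tensoring with $B_{a,b}\otimes B_{a,b}^*$ for $a,b\ge k$ lets us shift it further by $\pm(1-2a,1)$ or $\pm(1,1-2b)$. These vectors generate the group of all $(i,j)$ with $i\equiv j\pmod2$. So $Y\in\sT$, and therefore $C\in\sT$.

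Finally, Silver and Whitten showed that every knot admits a ribbon concordance to a hyperbolic knot \cite{SW}. By Zemke's theorem, passing to that knot preserves the summand $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modules}]
Suppose first that the module $M$ lies in odd gradings. Let $Z_v$ be the 2-skeleton of the bar construction on the finite group $M_{(1,1)-2v}$. This is functorial, so it defines a diagram, and $\bigoplus_v\widetilde H_1(Z_v;\F)\cong M$. The homology of $C(Z)$ splits as an $\sR$-module according to the dimension of the cells, so it contains $M$ as a summand. For even gradings use a suspension, and for general $M$ use a wedge of the two diagrams.
\end{proof}

\section{Immersed curves with local systems}\label{sec:curves}

We recall the complex of a decorated curve from \cite{Han}. Put the closed curve $\gamma$ in minimal position with respect to the vertical line through the marked points. Each intersection point $j$ contributes a copy of $\sRhat^r$ to $\widehat C(\gamma,P)$, in a bigrading $\gr(j)$. An arc of $\gamma$ that passes $a$ marked points has \emph{length} $a$. It contributes a horizontal arrow $U^a$ if it lies to the right of the line, and a vertical arrow $V^a$ if it lies to the left. Each arrow points in the direction in which its arc turns counterclockwise. One arrow is multiplied by the matrix $P$, and the others by the identity.

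Thus each $j$ is an endpoint of one horizontal and one vertical arrow. The rotation number of $\gamma$ is half the difference between the numbers of arrows that point along and against $\gamma$. A reduced complex over $\sRhat$ decomposes uniquely into the complexes of arcs and of primitive closed curves with indecomposable local systems \cite{Han,KWZ,Pop1}.

\begin{lemma}\label{lem:curve-diagram}
If $\gamma$ has rotation number zero, then $\widehat C(\gamma,P)$, regarded as a complex of $\sR$-modules, is quasi-isomorphic to $C(Z)$ for some diagram $Z$.
\end{lemma}

\begin{proof}
Since the rotation number is zero, we can choose integers $h_j\ge2$ with $h_j\equiv\gr_w(j)\pmod2$ such that every arrow lowers $h_j$ by one. Define $f_j\in\Z^2$ by $\gr(j)=(h_j,h_j)-2f_j$. An arrow $U^a$ or $V^b$ from $j$ to $j'$ then has $f_j-f_{j'}=(a,0)$ or $(0,b)$. For each arrow out of $j$, fix a pointed self-map of a wedge of $r$ spheres of dimension $h_j-1$ that induces the matrix of the arrow modulo 2.

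Say that $j$ is \emph{present} at $v\in\Z^2$ if $v-f_j=(a,b)$ with $a,b\ge0$ and $ab=0$. Observe that if both ends of an arrow $j\to j'$ are present, then $j'$ has no arrow to a present index. Indeed, one of the two arrows would be horizontal and the other vertical.

Build $Z_v$ from a basepoint by attaching $r$ cells of dimension $h_j$ for each present $j$, as follows. Pinch the boundary of each cell into a wedge of two spheres. If $j$ has a horizontal arrow to a present $j'$, send the first spheres by the chosen map to the cells of $j'$, which form a wedge of spheres by the observation above. Otherwise send them to the basepoint. Treat the second spheres in the same way, using the vertical arrow.

For $v'=v+(1,0)$, define $Z_v\to Z_{v'}$ to be the identity on the cells present at both points and to collapse the others. We check that this respects the attaching maps. If $j$ is present at both points, then so is any horizontal target of $j$, while a vertical target of $j$ is absent at $v'$. If $j$ is present at $v$ but not at $v'$, then $v-f_j=(0,b)$ with $b>0$, and any target of $j$ is absent at $v'$. Define the vertical maps symmetrically. Both composites $Z_v\to Z_{v+(1,1)}$ are constant, so the squares commute. By construction, $\bigoplus_v\widetilde C_*(Z_v)=\widehat C(\gamma,P)$.

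If a coordinate of $v$ is smaller than that coordinate of every $f_j$, then $Z_v$ is a point. If it is larger, then the present indices are paired off by arrows with invertible matrices, so $\widetilde H_*(Z_v;\F)=0$. Collapsing the spaces of the second kind gives a diagram with finite support, and induces a quasi-isomorphism on chains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Write $\widehat C=\widehat C(\gamma,P)$. Suppose that $\widehat C$ is a direct summand of $\CFK_{\sRhat}(K)$. Lift a homogeneous basis adapted to the splitting to a basis of $\CFK_\sR(K)$. The off-diagonal blocks $\partial_{12}$ and $\partial_{21}$ of the differential are then divisible by $UV$. So $\partial_{11}^2=\partial_{12}\partial_{21}$ is divisible by $(UV)^2$, and $(\gamma,P)$ is unobstructed to first order.

Conversely, let $\widetilde\partial$ be a lift of the differential to a free $\sR$-module $\widetilde C$, with $\widetilde\partial^{\,2}=UV\chi$ and $\chi\equiv0\pmod{UV}$. Note that $\chi$ commutes with $\widetilde\partial$. So $D=\widetilde C\oplus\xi\widetilde C$ is a free complex with differential
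\[
\partial(x+\xi y)=\widetilde\partial x+UVy+\xi(\chi x+\widetilde\partial y).
\]
The map $D\to\widehat C$ that takes $x+\xi y$ to the class of $x$ is a surjective chain map. Its kernel is acyclic, because a cycle $UVx+\xi y$ has $y=\widetilde\partial x$ and so equals $\partial(\xi x)$. By Lemma \ref{lem:curve-diagram} and Theorem \ref{thm:main}, $D$ is a direct summand of $\CFK_\sR(K)$ for a hyperbolic ribbon knot $K$. Since $\chi\equiv0\pmod{UV}$, we have $D/UVD\cong\widehat C\oplus\xi\widehat C$ as complexes. So $(\gamma,P)$ occurs for $K$.

If all arcs have length at least two, the obvious lift satisfies the first order condition, since any two composable arrows consist of one horizontal and one vertical arrow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loop}]
Let $P$ be the $3\times3$ Jordan block with eigenvalue $1$. Let $K$ be a hyperbolic ribbon knot for which the $2\times2$ box of Section \ref{sec:example} occurs with the local system $P$. The curves of $\CFK_{\sRhat}(K)$ agree with those of the knot complement \cite[Section 1.3]{Han}. If the complement were of loop type, or if there were a basis that is both horizontally and vertically simplified, then these curves could all be drawn with one-dimensional local systems, provided that we allow non-primitive curves.

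A curve that runs $m$ times around a primitive curve corresponds to the local system $\F[t]/(t^m+1)$ on the primitive curve. Write $m=2^em'$ with $m'$ odd. The only Jordan block of this local system with eigenvalue $1$ has size $2^e$. So a block of size three cannot appear, and we have a contradiction.
\end{proof}

\section{Further considerations}\label{sec:further}

Our results concern summands with finite-dimensional homology, over $\F=\Z/2\Z$. They do not determine the rest of the complex. In particular they say nothing about which curves can be the distinguished component that carries the concordance invariants.

The hypothesis on the rotation number in Theorem \ref{thm:curves} comes from our method. The complex $C(Z)$ has a third grading, by the dimension of the cells, and a closed curve has such a grading only when its rotation number is zero. The proof that the first order condition is necessary applies to all closed curves, and some curves of nonzero rotation number satisfy it. For example, take a cycle of six arrows in which the horizontal arrows, and likewise the vertical ones, consist of two forward arrows of length two and one backward arrow of length three.

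\begin{question}
Does Theorem \ref{thm:curves} hold for closed curves of nonzero rotation number?
\end{question}

The knots constructed here are very large, and we have made no attempt to control their size. Local systems are trivial for knots of width at most two \cite{Pop2}.

\begin{question}
What are the smallest width and the smallest genus of a knot with a nontrivial local system?
\end{question}

\end{document}
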